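\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Wc}{\mathcal W}
\newcommand{\iu}{\mathrm i}
\newcommand{\La}{\Lambda}
\newcommand{\f}{\varphi}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1: #2.}}

\begin{document}

\title[The semilinear Baouendi-Grushin equation]{Small-time null-controllability of the semilinear Baouendi-Grushin equation: the critical degeneracy exponent is five}
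\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $(\partial_t-\partial_x^2-q(x)^2\partial_y^2)f=F(f)+\mathbf 1_\omega u$, where $|q(x)|$ is comparable to $|x|^\gamma$ and the control acts away from the line $x=0$. For $F=0$, null-controllability requires a positive time if $\gamma=1$ and fails in every time if $\gamma>1$. We prove that a power nonlinearity moves this threshold from $1$ to $5$. Let $F(f)=\pm|f|^{p-1}f$, where $p>1$ is not an odd integer. With a vertical control strip on each side of the degeneracy, the equation is small-time locally null-controllable if and only if $\gamma<5$. For $\gamma<4$, any neighbourhood of a loop around the cylinder is enough. In particular, the minimal time of the classical Baouendi-Grushin equation disappears. No locally Lipschitz nonlinearity does better than $5$, and for analytic nonlinearities the threshold stays at $1$.

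The positive result uses the harmonics that $F$ creates from a travelling wave, together with a product formula for complex solutions of a Schr\"odinger equation. The obstruction at $5$ comes from a Carleman estimate and a count of metric entropy.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

\subsection{The semilinear Baouendi-Grushin equation}

Let $I=(-L_-,L_+)$ with $L_\pm>0$, $\T=\R/2\pi\Z$ and $\Omega=I\times\T$. Throughout the article, $q\in C^0(\overline I)\cap C^1(\overline I\setminus\{0\})$ is nondecreasing and satisfies
\begin{equation}\label{eq-q}
c|x|^\gamma\le|q(x)|\le C|x|^\gamma\qquad(x\in I)
\end{equation}
for some $\gamma,c,C>0$. We call $\gamma$ the \emph{degeneracy exponent}. Given an open set $\omega\subset\Omega$ and a locally Lipschitz function $F\colon\R\to\R$ with $F(0)=0$, we consider
\begin{equation}\label{eq-main}
\left\{\begin{array}{ll}
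(\partial_t-\partial_x^2-q(x)^2\partial_y^2)f=F(f)+\mathbf 1_\omega u&\text{in }(0,T)\times\Omega,\\
f=0&\text{on }(0,T)\times\partial\Omega,\\
f(0)=f_0&\text{in }\Omega.
\end{array}\right.
\end{equation}
Let $\Lc$ be the Friedrichs extension of $-\partial_x^2-q^2\partial_y^2$. It comes from a Dirichlet form, so $e^{-t\Lc}$ is a contraction on both $L^2(\Omega)$ and $L^\infty(\Omega)$. A \emph{trajectory} is a real bounded function $f\in C^0([0,T];L^2(\Omega))$ that solves \eqref{eq-main}, in the sense of Duhamel's formula, for some $u\in L^2((0,T)\times\omega)$. The energy estimate bounds $\partial_xf$ and $q\partial_yf$ in $L^2((0,T)\times\Omega)$.

Our main examples are the homogeneous nonlinearities
\begin{equation}\label{eq-F}
F(s)=a_+s^p\ \text{ for }s\ge0,\qquad F(s)=a_-|s|^p\ \text{ for }s\le0,\qquad p>1,\quad a_\pm\in\R.
\end{equation}
Among them, $\pm|s|^{p-1}s$ is a polynomial only if $p$ is an odd integer, and $\pm|s|^p$ only if $p$ is an even integer.

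\subsection{Control problem}

\begin{definition}
Equation \eqref{eq-main} is \emph{locally null-controllable} on $\omega$ in time $T$ if, for every $\eta>0$, there is $\delta>0$ such that every $f_0$ with $\|f_0\|_{L^\infty}\le\delta$ is the initial state of a trajectory with
\[
f(T)=0,\qquad\|f\|_{L^\infty}+\|u\|_{L^2}\le\eta .
\]
It is \emph{small-time locally null-controllable} on $\omega$ if this holds for every $T>0$.
\end{definition}

Suppose that $F=0$ and that $\omega$ is a vertical strip at positive distance from $\{x=0\}$. For $q^2=|x|^{2\gamma}$, Beauchard, Cannarsa and Guglielmi \cite{BCG} proved that null-controllability holds in every time if $\gamma<1$, only after a positive minimal time if $\gamma=1$, and never if $\gamma>1$. For $\gamma=1$, Dard\'e, Koenig and Royer \cite{DKR} computed the minimal time for general $q$ and for bands $\omega$ bounded by two graphs.

We ask whether these obstructions survive a nonlinear perturbation. The term \eqref{eq-F} does not appear in the linearization at $0$, and we only allow small states and small controls. Nevertheless, the obstructions do not survive in general.

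\subsection{Main results}

\subsubsection{Null-controllability in small time}

\begin{theorem}\label{th-pos}
Let $F$ be of the form \eqref{eq-F} and not a polynomial. Assume one of the following.
\begin{enumerate}
\item[(i)] $\gamma<4$, and $\omega$ contains a closed path that separates $\{-L_-\}\times\T$ from $\{L_+\}\times\T$.
\item[(ii)] $\gamma<5$, and $\omega$ contains a vertical strip $(a,b)\times\T$ on each side of $\{x=0\}$.
\end{enumerate}
Then \eqref{eq-main} is small-time locally null-controllable on $\omega$. If $\gamma<1$, the conclusion holds for every $F$ of the form \eqref{eq-F}.
\end{theorem}

Case (i) with $\gamma=1$ covers all the functions $q$ and all the control sets of \cite[Theorems 1.4 and 1.6]{DKR}. The minimal time found there becomes zero when one adds, for instance, the term $\pm|f|f$. For $\gamma>1$, the theorem applies to equations whose linearization is not null-controllable in any time.

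\subsubsection{Lack of null-controllability}

In the next two theorems, $0<a<\min(L_-,L_+)$ and $\omega\subset\{|x|>a\}$. Let $\mathcal X$ be the Fr\'echet space of real smooth functions on $\Omega$ supported in $\{|x|\le a/4\}$. The first obstruction holds for every nonlinearity, and for trajectories of any size.

\begin{theorem}\label{th-neg}
Let $\gamma\ge5$. There is $T_0\in(0,+\infty]$, depending only on $q$ and $a$, and infinite if $\gamma>5$, with the following property. For every locally Lipschitz $F$ and every $T<T_0$, the set of $f_0\in\mathcal X$ that are the initial state of a trajectory with $f(T)=0$ is meagre in $\mathcal X$.
\end{theorem}

The second one explains why polynomials are excluded from Theorem \ref{th-pos}.

\begin{theorem}\label{th-analytic}
Let $\gamma\ge1$, and let $F$ be real-analytic near $0$ with $F(0)=F'(0)=0$. There is $T_1\in(0,+\infty]$, infinite if $\gamma>1$, such that \eqref{eq-main} is not locally null-controllable on $\omega$ in any time $T<T_1$.
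\end{theorem}

\subsubsection{The critical exponent}

\begin{theorem}\label{th-main}
Let $F$ be of the form \eqref{eq-F}. Assume that $\omega$ is at positive distance from $\{x=0\}$ and contains a vertical strip on each side of this line. Set
\[
\gamma_*=1\ \text{ if $F$ is a polynomial},\qquad\gamma_*=5\ \text{ otherwise}.
\]
If $\gamma<\gamma_*$, equation \eqref{eq-main} is locally null-controllable on $\omega$ in every time. If $\gamma=\gamma_*$, this fails for all small times. If $\gamma>\gamma_*$, it fails for all times.
\end{theorem}

\subsubsection{Comments}

\begin{itemize}
\item The value $5$ has a heuristic explanation. A wave with frequency $m$ in $y$ and $\sigma$ in $t$ is damped by about $\exp(-c(|m|+|\sigma|^{1/2}))$ between $\omega$ and $\{x=0\}$. So about $A^3$ waves cross this region with a loss at most $e^{-A}$. The diffusion reduces the frequency $n$ by $\exp(-cT|n|^{2/(1+\gamma)})$. At precision $e^{-A}$, about $A^{(1+\gamma)/2}$ frequencies therefore have to be controlled. In the linear equation a wave acts only on its own frequency in $y$, which gives the condition $(1+\gamma)/2<1$. A nonlinearity that is singular at $0$ can convert frequency in $t$ into frequency in $y$. Then only the number of waves matters, and the condition becomes $(1+\gamma)/2<3$.
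\item The proof is quantitative. A datum of size $\delta$ is steered to zero in time $C|\log\delta|^{-\varepsilon}$ for some $\varepsilon>0$, with a state and a control of size $C\delta^{1/(2p)}$. One may also add higher-order terms to $F$ (Remark \ref{rk-perturb}).
\item We do not know whether a single strip suffices when $4\le\gamma<5$, or whether a large time suffices when $\gamma=5$. Theorem \ref{th-pos} also says nothing about control sets that miss a horizontal line.
\end{itemize}

\subsection{Bibliographical comments}

\subsubsection{On the Baouendi-Grushin equation}

After \cite{BCG}, the minimal time for vertical strips was determined in \cite{BMM,BDE,ABM}. Obstructions due to the shape of $\omega$ were found in \cite{Koenig} and developed in \cite{DK,DKR}. Almost-Riemannian surfaces are treated in \cite{Vanlaere,BHT}, and approximate controllability for analytic hypoelliptic operators in \cite{LL}. All these works concern linear equations.

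The usual routes to a semilinear result are Carleman estimates that allow a bounded potential \cite{FI} and the source term method \cite{LTT}. Both rest on small-time null-controllability of the linear equation, which fails for $\gamma\ge1$. We know of no earlier null-controllability theorem for a nonlinear Baouendi-Grushin equation with $\gamma\ge1$ and a control acting away from the degeneracy.

\subsubsection{Some related methods}

The use of a nonlinearity to reach directions that the linearization misses goes back to Coron's return method \cite{Coron}; see \cite{CGR} for a parabolic system and \cite{AS} for the generation of high frequencies from low ones. Our expansion in the amplitude is in the spirit of Coron and Cr\'epeau \cite{CC}. Here infinitely many directions are missing, and the main task is to reach them at a small enough cost to run an iteration like that of Lebeau and Robbiano \cite{LR}.

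We build solutions from their Cauchy data in $x$, as in the flatness approach \cite{MRR16}, and we use the moment method \cite{FR}. Our travelling wave separates the exponents of the moment problem in the same way as the moving control of \cite{MRR13}. Metric entropy was used to disprove exact controllability by Shirikyan \cite{Shirikyan}, and to prove instability of an inverse problem by Mandache \cite{Mandache}.

\section{Null-controllability in small time}\label{sec-pos}

In this section we prove Theorem \ref{th-pos}. Three statements about one-dimensional problems (Proposition \ref{prop-spec} and Lemmas \ref{lem-carrier} and \ref{lem-coupling}) are proved later, in Section \ref{sec-spec}.

\subsection{Notation}

A cutoff argument will reduce the theorem to two cases.
\begin{itemize}
\item Case I: $\gamma<4$, and $\omega$ contains a vertical strip in $\{x>0\}$.
\item Case II: $\gamma<5$, and $\omega$ contains a vertical strip on each side of $\{x=0\}$.
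\end{itemize}
Fix $\theta\in C^\infty(\overline I;[0,1])$, equal to $1$ near $0$, with $\supp\theta'\times\T\subset\omega$. In Case I, we take $\theta=1$ on $[-L_-,0]$ and $\theta=0$ near $L_+$. In Case II, we take $\theta=0$ near $\partial I$.

A \emph{free solution} is a classical solution $z$ of $\partial_tz=\partial_x^2z+q^2\partial_y^2z$ on $\R\times\overline\Omega$ that is a trigonometric polynomial in $y$. In Case I we also require $z=0$ at $x=-L_-$. Then $\theta z$ satisfies the Dirichlet condition, and
\begin{equation}\label{eq-cut}
(\partial_t+\Lc)(\theta z)=-2\theta'\partial_xz-\theta''z
\end{equation}
is supported in $\omega$.

Let $\La$ be a large parameter and $\varepsilon\in(0,1/100)$. We set
\[
\tau=\La^{-\varepsilon},\qquad\ell=\tau^5,\qquad A=\La\ell,\qquad B=\La\tau^4,\qquad
S=\begin{cases}A\sqrt\La&\text{in Case I},\\A^2&\text{in Case II}.\end{cases}
\]
In Sections \ref{sec-pos} and \ref{sec-spec}, all statements are meant for $\La$ large enough, and the constants $c,C>0$ depend only on $q,F,\omega,\varepsilon$. The letter $K$ denotes a quantity $\exp(CA\log\La)$, where $C$ may change from line to line. Note that $A\log\La\ll B\ll\La\tau^3$.

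Let $\lambda_{n,1}<\lambda_{n,2}<\cdots$ be the Dirichlet eigenvalues of $-\partial_x^2+n^2q^2$ on $I$, with real normalized eigenfunctions $\f_{n,j}=\f_{-n,j}$. For $\alpha=(n,j)$, the functions $e_\alpha=(2\pi)^{-1/2}\f_\alpha(x)e^{\iu ny}$ form an orthonormal eigenbasis of $\Lc$. We call $\alpha$ a \emph{mode} if $\lambda_\alpha\le\La$.

\begin{proposition}\label{prop-spec}
We have $\lambda_{n,j}\ge c(|n|^{2/(1+\gamma)}+j^2)$ and $\|\f_\alpha\|_{L^\infty}\le C\sqrt{\lambda_\alpha}$. In particular, all modes satisfy $|n|\le N:=C\La^{(1+\gamma)/2}$ and $j\le C\sqrt\La$. Moreover:
\begin{enumerate}
\item[(i)] if $\gamma\ge1$, every mode with $n\ne0$ satisfies $j\le CN/|n|$;
\item[(ii)] the eigenvalues of two distinct modes with the same $n$ differ by at least $c/\La$;
\item[(iii)] for a fixed open interval $I_0\subset I$, every mode satisfies $\|\f_\alpha\|_{L^2(I_0)}\ge e^{-C(|n|+\sqrt\La)}$.
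\end{enumerate}
\end{proposition}

We now fix $\varepsilon$ so small that
\begin{equation}\label{eq-budget}
N\le SA\ell^6 .
\end{equation}
This is the only place where the upper bound on $\gamma$ is used. If $\gamma<1$, we also require $N\le A$.

The \emph{moments} of a function $h$ on $\R\times\Omega$ are
\[
M_\alpha(h)=\int_\R e^{\lambda_\alpha t}\langle h(t),e_\alpha\rangle\,dt .
\]
A family $(b_\alpha)$ is called \emph{real} if $b_{-n,j}=\overline{b_{n,j}}$. The moments of a real function form a real family.

Finally, for $m\ge1$ and $\mu\in\mathbb C$, let $\psi_\mu$ be the solution of
\[
\psi_\mu''=(\mu+m^2q^2)\psi_\mu,\qquad
\begin{cases}(\psi_\mu,\psi_\mu')(-L_-)=(0,1)&\text{in Case I},\\(\psi_\mu,\psi_\mu')(0)=(1,0)&\text{in Case II}.\end{cases}
\]
Thus $e^{\mu t+\iu my}\psi_\mu(x)$ is a free solution. For $x\in I$, the entire function $\mu\mapsto\psi_\mu(x)$ is positive on $[0,+\infty)$ and has only negative zeros; see \eqref{eq-product}. We define its powers on $\{\Re\mu>0\}$ by continuation from $\mu>0$.

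\subsection{Travelling waves}

We would like to linearize $F$ around the travelling wave
\[
V^0=\Re\big(e^{(\La+\iu\sigma)t+\iu my}\psi_{\La+\iu\sigma}(x)\big).
\]
This wave grows, so it has to be switched off. The next lemma does this with almost no effect on the high frequencies.

\begin{lemma}\label{lem-carrier}
Let $1\le m\le A$ be an integer and $\ell^{-4}\le\sigma\le A$. There is a real free solution $V=V_{m,\sigma}$ such that
\begin{enumerate}
\item[(i)] $|V|+|\partial_xV|\le Ke^{-\La|t|}$;
\item[(ii)] $|V-V^0|\le e^{-c\La}$ for $t\le2\ell$;
\item[(iii)] $|M_\alpha(F(\theta V))|\le K\exp\big(-\ell^2\sigma|n|/(2m)\big)$ for every mode $\alpha=(n,j)$.
\end{enumerate}
\end{lemma}

In the rest of this subsection and in the next one, $\gamma\ge1$ and $F$ is not a polynomial. Let $d_k$ be the $k$-th Fourier coefficient of $y\mapsto F'(\cos y)$. By Cauchy's beta integral \cite[(5.12.5)]{DLMF},
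\[
d_k=\frac p\pi\big(a_+-(-1)^ka_-\big)\int_0^{\pi/2}\cos^{p-1}y\,\cos ky\,dy
=\frac{\big(a_+-(-1)^ka_-\big)\Gamma(p+1)}{2^p\,\Gamma(\frac{p+1+k}2)\,\Gamma(\frac{p+1-k}2)} .
\]
By the reflection and Stirling formulas, for large $k$, $|d_k|$ is comparable to
\[
\big|a_+-(-1)^ka_-\big|\,\big|\sin\tfrac{\pi(p+1-k)}2\big|\,k^{-p}.
\]
This vanishes for both parities of $k$ only if $F$ is a polynomial. We can therefore fix a parity such that
\begin{equation}\label{eq-dk}
|d_k|\ge ck^{-p}\quad\text{for all large $k$ of this parity.}
\end{equation}

Let $A\le D<N$. We will act on the \emph{band} of modes with $D<|n|\le D/\ell$. Choose
\[
m=\lfloor\min(A,DA/S)\rfloor\ge1,\qquad\sigma_0=\ell Sm/D .
\]
By Proposition \ref{prop-spec}, there is an integer $1\le\kappa\le C\min(N/D,\sqrt\La)$ that bounds the number of modes with any given frequency $n$, $|n|>D$. Since $\sigma_0\ge\frac\ell2\min(SA/D,A)$, condition \eqref{eq-budget} gives
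\begin{equation}\label{eq-sigma}
\kappa\ell^{-4}\le\sigma_0\le\ell A .
\end{equation}

Let $\alpha=(n,j)$ be a mode of the band with $n>0$. Write $n=km+m'$, where $k$ has the parity chosen in \eqref{eq-dk} and $0\le m'<2m$. Then
\begin{equation}\label{eq-k}
n/m\ge S/A\ge\sqrt\La,\qquad\ell S/2\le k\sigma_0\le S .
\end{equation}
Let $\tilde\psi_\nu$ solve $\tilde\psi_\nu''=(\nu+m'^2q^2)\tilde\psi_\nu$. Its Cauchy data are $(0,1)$ at $-L_-$ in Case I, and $(\f_\alpha(0),\f_\alpha'(0))$ at $0$ in Case II. These data are bounded by $\La^C$, so Gronwall's lemma gives
\begin{equation}\label{eq-gronwall}
|\psi_\nu|+|\psi_\nu'|+|\tilde\psi_\nu|+|\tilde\psi_\nu'|\le e^{C(A+\sqrt{|\nu|})}\qquad(\nu\in\mathbb C).
\end{equation}
The strength of our action on $\alpha$ will be measured by the function
\begin{equation}\label{eq-J}
J_\alpha(\zeta)=\int_I\theta^p\,\f_\alpha\;\psi_{\La-\zeta}^{(p-1+k)/2}\;\psi_{\La+\zeta}^{(p-1-k)/2}\;\tilde\psi_{k\zeta-\lambda_\alpha-(p-1)\La}\,dx
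\end{equation}
at the point $\zeta=-\iu\sigma$.

\begin{lemma}\label{lem-coupling}
There is $C_*$ such that, for every such $\alpha$, the set of $\sigma\in[\sigma_0,2\sigma_0]$ with $|J_\alpha(-\iu\sigma)|\ge e^{-C_*A}$ has measure at least $\sigma_0/2$.
\end{lemma}

We say that these values of $\sigma$ are \emph{good} for $\alpha$.

\subsection{Acting on one mode}

\begin{lemma}\label{lem-probe}
Let $\sigma$ be good for $\alpha$, and $V=V_{m,\sigma}$. There is a complex free solution $w_\alpha$ such that $|w_\alpha|+|\partial_xw_\alpha|\le Ke^{-\La|t|}$ and, for every mode $\alpha'=(n',j')$ with $|n'|>D$,
\[
M_{\alpha'}\big(\theta^pF'(V)w_\alpha\big)=\delta_{\alpha\alpha'}+O(e^{-c\La}).
\]
\end{lemma}

\begin{proof}
We look for $w_\alpha$ with frequency $m'$ in $y$. The moment then vanishes unless $n'=k'm+m'$ for some $k'\in\Z$. Let $\mathcal P$ be the set of modes of this form with $|n'|>D$, and put
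\[
\nu_{\alpha'}=-\lambda_{\alpha'}-(p-1)\La-\iu k'\sigma\qquad(\alpha'\in\mathcal P).
\]

\step1{An interpolating function} At most $\kappa$ elements of $\mathcal P$ share the same $k'$. Hence
\[
H(\nu)=\sinh(\pi\nu/\sigma)^\kappa\prod_{\alpha'\in\mathcal P\setminus\{\alpha\}}\frac{\nu-\nu_{\alpha'}}{\nu+\iu k'\sigma}
\]
is entire. We claim that
\begin{equation}\label{eq-H}
|H(\nu)|\le Ke^{\ell|\Re\nu|},\qquad|H(\nu_\alpha)|\ge K^{-1}.
\end{equation}
Each factor of the product is at most $1+p\La/|\nu+\iu k'\sigma|$ in modulus, and $k'$ takes at most $\La^C$ values. At distance at least $\sigma/4$ from $\iu\sigma\Z$, the product is thus bounded by $\exp(C\kappa\La\sigma^{-1}\log\La)$. Since $\pi\kappa/\sigma\le\ell$ by \eqref{eq-sigma}, the upper bound holds there. The maximum principle extends it to the remaining discs.

At $\nu_\alpha$, the hyperbolic sine has modulus at least $1$, and each factor of the product has modulus at least $(1+p\La/|\nu_\alpha-\nu_{\alpha'}|)^{-1}$. If $k'\ne k$, we use $|\nu_\alpha-\nu_{\alpha'}|\ge|k-k'|\sigma$ and argue as before. The fewer than $\kappa$ factors with $k'=k$ are at least $c\La^{-2}$ by Proposition \ref{prop-spec}(ii). This proves \eqref{eq-H}.

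\step2{Definition of the solution} Set
\[
R(\nu)=\frac{H(\nu)}{H(\nu_\alpha)}\exp\Big(\frac{(\nu-\nu_\alpha)^2}{\La^{3/2}}\Big),\qquad
W(t,x)=\frac1{2\pi\iu}\int_{\Re\nu=\xi}e^{\nu t}R(\nu)\tilde\psi_\nu(x)\,d\nu .
\]
By Gaussian decay, the integral does not depend on $\xi\in\R$, the function $w=e^{\iu m'y}W$ is a free solution, and $\int_\R e^{-\nu t}W(t,x)\,dt=R(\nu)\tilde\psi_\nu(x)$ for every $\nu$.

We have $|\nu_\alpha|\le CA^2$ by \eqref{eq-k}. Using \eqref{eq-gronwall} and \eqref{eq-H}, first with $\xi=\pm\La$ and then with $\xi=-\La^{5/4}$, we get
\begin{equation}\label{eq-W}
|W|+|\partial_xW|\le Ke^{-\La|t|}\quad(t\in\R),\qquad
|W|\le e^{2\La-\La^{5/4}(t-\ell)}\le e^{-\La^{5/4}t/4}\quad(t\ge2\ell).
\end{equation}

\step3{Computation of the moments} Let $\hat p=\min(1,p-1)$. Then
\begin{equation}\label{eq-holder}
|F'(s)-F'(s')|\le C|s-s'|^{\hat p}(|s|+|s'|)^{p-1-\hat p}.
\end{equation}
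By Lemma \ref{lem-carrier}(ii) for $t\le2\ell$, and by \eqref{eq-W}, replacing $V$ by $V^0$ changes $M_{\alpha'}(\theta^pF'(V)w)$ by $O(e^{-c\La})$. By homogeneity, the coefficient of $e^{\iu k'my}$ in $F'(V^0)$ is
\[
d_{k'}\,e^{((p-1)\La+\iu k'\sigma)t}\;\psi_{\La+\iu\sigma}^{(p-1+k')/2}\;\psi_{\La-\iu\sigma}^{(p-1-k')/2}.
\]
The integral in $t$ that defines $M_{\alpha'}(\theta^pF'(V^0)w)$ therefore produces the factor $R(\nu_{\alpha'})\tilde\psi_{\nu_{\alpha'}}(x)$. So this moment is $0$ if $\alpha'\ne\alpha$, and is $\sqrt{2\pi}\,d_kJ_\alpha(-\iu\sigma)$ if $\alpha'=\alpha$. The last number has modulus at least $K^{-1}$, and we obtain $w_\alpha$ by dividing $w$ by it.
\end{proof}

\subsection{The problem at leading order}

\begin{proposition}\label{prop-leading}
Let $g$ be real with $\|g\|_{L^\infty(\Omega)}\le1$. There are a real free solution $z$ and a real function $u_2$ supported in $[-\ell,\ell]\times\omega$ such that $v=\theta z$ and $u_1=(\partial_t+\Lc)v$ satisfy
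\begin{gather}
|v|+|u_1|+|u_2|\le e^{CB}\min\big(1,e^{-\La(|t|-\tau^2)}\big),\label{eq-size}\\
\big|\langle g,e_\alpha\rangle+M_\alpha(F(v)+u_2)\big|\le e^{-B}\qquad\text{whenever }\lambda_\alpha\le\tau^2\La.\label{eq-moments}
\end{gather}
\end{proposition}

\begin{proof}
In this proof we only consider modes with $\lambda_\alpha\le\tau^2\La$. If $\gamma<1$, all of them satisfy $|n|\le A$. We then take $z=0$ and go directly to Step 3.

\step1{One band} Fix a band. By Lemma \ref{lem-coupling} and Fubini's theorem, given any set of its modes with $n>0$, some $\sigma$ is good for at least half of them. So these modes can be split into $O(\log\La)$ groups $\mathcal G_i$, each with a common good value $\sigma_i$. Let $V_i=V_{m,\sigma_i}$.

Let $(b_\alpha)$ be a real family supported in the band, with $|b_\alpha|\le e^{C_0B}$. Let $t_i\ge0$ be times of size $O(\tau^3\log\La)$, so that $e^{\lambda_\alpha t_i}\le K$. With $h=e^{-C_1B}$, define
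\[
w_i=2\Re\sum_{\alpha\in\mathcal G_i}e^{-\lambda_\alpha t_i}b_\alpha w_\alpha,\qquad
v_i(t)=h^{-1/p}\,\theta\,(V_i+hw_i)(t-t_i).
\]
Homogeneity and \eqref{eq-holder} give
\[
F(v_i)(t+t_i)=h^{-1}F(\theta V_i)+\theta^pF'(V_i)w_i+O\big(h^{\hat p}e^{p(C_0+1)B}e^{-p\La|t|}\big).
\]
For $|n|>D$, the moments of the first term are at most $h^{-1}Ke^{-\ell^3S/2}\le e^{-\La}$ by Lemma \ref{lem-carrier}(iii). Those of the second term are given by Lemma \ref{lem-probe}. If $C_1$ is large in terms of $C_0$, we obtain
\begin{equation}\label{eq-band}
\Big|\sum_iM_\alpha(F(v_i))-b_\alpha\Big|\le e^{-2B}\qquad\text{for all $\alpha$ with }|n|>D,
\end{equation}
including the modes above the band, for which $b_\alpha=0$. By \eqref{eq-cut},
\begin{equation}\label{eq-vi}
|v_i|+|(\partial_t+\Lc)v_i|\le e^{CB-\La|t-t_i|},
\end{equation}
where $C$ depends on $C_0$.

\step2{All bands} The range $A<|n|\le N$ is covered by the bands with $D=A,A/\ell,A/\ell^2,\dots$, and their number is bounded independently of $\La$. We apply Step 1 to them from the highest to the lowest. The times $t_i$ are successive multiples of $\tau^3$, each used once. In each band, $b_\alpha$ is $-\langle g,e_\alpha\rangle$ minus the moments of the functions $F(v_i)$ already constructed. By \eqref{eq-vi}, it is bounded by $e^{CB}$. The constant increases only a bounded number of times. By \eqref{eq-band}, we end with
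\[
\langle g,e_\alpha\rangle+\sum_iM_\alpha(F(v_i))=O(e^{-2B})\qquad(|n|>A).
\]
Let $v$ be the sum of all the $v_i$. At any time $t$, all the $t_i$ but one are at distance at least $\tau^3/2$ from $t$. Hence
\[
\Big|F(v)-\sum_iF(v_i)\Big|\le\exp\Big(CB-\tfrac14\La\tau^3-\tfrac12\La\min_i|t-t_i|\Big).
\]
The moments of this difference are $O(e^{-2B})$. This gives \eqref{eq-moments} for $|n|>A$, provided that $u_2$ only contains frequencies $|n|\le A$.

\step3{Low frequencies} Choose an open interval $I_0$ with $\overline{I_0}\times\T\subset\omega$. Choose $\chi\ge0$ supported in $[-1,1]$, with $\int\chi=1$ and $|\chi^{(i)}|\le C^{i+1}i!^2$. For $\alpha=(n,j)$ with $|n|\le A$, let $\chi_\alpha$ be the multiple of $\chi(t/\ell)$ such that $\int e^{\lambda_\alpha t}\chi_\alpha\,dt=1$, and set
\[
\rho_\alpha=\prod_{j'\ne j}\frac{-\partial_t-\lambda_{n,j'}}{\lambda_{n,j}-\lambda_{n,j'}}\;\chi_\alpha ,
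\]
where the product runs over the modes with the same $n$. Then $\int e^{\lambda_{n,j'}t}\rho_\alpha\,dt=\delta_{jj'}$. There are at most $C\sqrt\La$ factors, so $|\rho_\alpha|\le K$ by Proposition \ref{prop-spec}(ii). We take
\[
u_2=-\sum_{|n|\le A}\big(\langle g,e_\alpha\rangle+M_\alpha(F(v))\big)\,\rho_\alpha(t)\,\frac{\mathbf 1_{I_0}(x)\,e_\alpha}{\|\f_\alpha\|_{L^2(I_0)}^2}.
\]
It is bounded by $e^{CB}$ by Proposition \ref{prop-spec}(iii), and it makes the left-hand side of \eqref{eq-moments} vanish for $|n|\le A$.
\end{proof}

\subsection{From the leading order to the nonlinear equation}

\begin{proof}[Proof of Theorem \ref{th-pos}]
We begin with Cases I and II.

\step1{One reduction of the state} Let $\delta=e^{-C_2B}$, where $C_2$ is a large constant, and let $\|f_0\|_{L^\infty}\le\delta$. We work on $[-\tau,\tau]$ with $f(-\tau)=f_0$. Apply Proposition \ref{prop-leading} to $g=\delta^{-1}e^{-\tau\Lc}f_0$, and use the control
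\[
u=\delta^{1/p}u_1+\delta u_2 .
\]
Then $f=\delta^{1/p}v+r$, where
\[
(\partial_t+\Lc)r=F(\delta^{1/p}v+r)+\delta u_2,\qquad r(-\tau)=f_0-\delta^{1/p}v(-\tau).
\]
By \eqref{eq-size}, $|v(t)|\le\delta^2$ for $|t|\ge\tau/2$. As long as $|r|\le\delta^{1/p}$, Duhamel's formula in $L^\infty$ gives $|r|\le\delta e^{CB}$, with $C$ independent of $C_2$. For large $C_2$ this is much smaller than $\delta^{1/p}$. So $r$ exists on $[-\tau,\tau]$ with this bound, and
\begin{equation}\label{eq-nl-error}
|f|+|u|\le\delta^{1/(2p)},\qquad|F(f)-\delta F(v)|\le e^{CB}\delta^{1+(p-1)/p}\le\delta e^{-B}.
\end{equation}
It follows that $f(\tau)=\delta Z+O(\delta e^{-B})$ in $L^\infty$, where
\[
Z=e^{-\tau\Lc}g+\int_{-\tau/2}^{\tau/2}e^{-(\tau-t)\Lc}\big(F(v)+u_2\big)(t)\,dt .
\]
If $\lambda_\alpha\le\tau^2\La$, then $|\langle Z,e_\alpha\rangle|\le2e^{-B}$ by \eqref{eq-size} and \eqref{eq-moments}. For all other $\alpha$, we use $|\langle Z,e_\alpha\rangle|\le e^{CB-\tau\lambda_\alpha/2}$. Summing with Proposition \ref{prop-spec} gives
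\[
\|Z\|_{L^\infty}\le\La^C\big(e^{-B}+e^{CB-\La\tau^3/4}\big).
\]
Therefore $\|f(\tau)\|_{L^\infty}\le\delta e^{-B/2}=\delta^{1+c_2}$, where $c_2=1/(2C_2)$.

\step2{Iteration} Every small $\delta$ equals $e^{-C_2B}$ for some large $\La$, and then $2\tau\le C|\log\delta|^{-\varepsilon}$. We apply Step 1 successively with $\delta_i=\delta^{(1+c_2)^i}$, $i\ge0$. The total time is at most $C|\log\delta|^{-\varepsilon}$. By \eqref{eq-nl-error}, the state and the control are bounded by $\delta^{1/(2p)}$ and tend uniformly to $0$ at the final time. We extend both by $0$. This proves the result in Cases I and II. In particular, (ii) holds. By the change of variable $x\mapsto-x$, any vertical strip suffices when $\gamma<4$.

\step3{Non-rectangular control sets} Assume (i). We use the cutoff argument of \cite{DK,DKR}. Mollify the indicator function of the connected component of $\{-L_-\}\times\T$ in the complement of the path. This gives a smooth $\chi$, equal to $1$ near $x=-L_-$ and to $0$ near $x=L_+$, that takes only the values $0$ and $1$ outside a compact subset of $\omega$.

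Let $f_+$ and $f_-$ steer $f_0$ to $0$ in time $T$, with controls in vertical strips where $\chi=0$ and $\chi=1$ respectively. Set $f=\chi f_++(1-\chi)f_-$. Then $f(0)=f_0$, $f(T)=0$, and $u=(\partial_t+\Lc)f-F(f)$ vanishes outside $\omega$. The energy estimates for $f_\pm$ give $\|u\|_{L^2}\le C\delta^{1/(2p)}$.
\end{proof}

\begin{remark}\label{rk-perturb}
The theorem still holds if one adds to $F$ a locally Lipschitz term that is $O(|s|^{p'})$ near $0$, with $p'>p$. In Step 1 this term contributes at most $(\delta^{1/p}e^{CB})^{p'}$, which is less than $\delta e^{-B}$ for large $C_2$.
\end{remark}

\section{Lack of null-controllability}\label{sec-neg}

In this section, $\La$ and $A$ are free large parameters, and $\|\cdot\|$ is an $L^2$ norm.

\subsection{A backward estimate}

Both negative results use a quantitative form of backward uniqueness. The proof follows the weighted method of Lees and Protter \cite{LP}.

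\begin{lemma}\label{lem-backward}
Let $(\partial_t+\Lc)g=h$ on $(0,T)$, with $\|h(t)\|\le M\|g(t)\|+\varrho(t)$. Assume that $\|\Lc^{1/2}g(0)\|^2\le\La\|g(0)\|^2$, where $\La\ge\max(1,2M^2T)$. Then
\[
\|g(0)\|\le2e^{3\La T}\big(\|g(T)\|+\|\varrho\|_{L^2(0,T)}\big).
\]
\end{lemma}

\begin{proof}
Let $\phi(t)=2\La t+\La t^2/(2T)$ and $z=e^\phi g$, so that $e^\phi h=z'+(\Lc-\phi')z$. By maximal regularity,
\[
\int_0^T\|e^\phi h\|^2\ge2\Re\int_0^T\langle z',(\Lc-\phi')z\rangle
\ge\La\|z(0)\|^2-3\La\|z(T)\|^2+\frac\La T\int_0^T\|z\|^2 .
\]
The left-hand side is at most $2M^2\int_0^T\|z\|^2+2e^{2\phi(T)}\|\varrho\|^2$, and its first term is absorbed.
\end{proof}

\subsection{Counting the information that crosses a strip}

Let $x_0=\pm a/2$ and $J=[x_0-a/4,x_0+a/4]$. For a function $g$ on $(0,T)\times J\times\T$, we denote by $g_{\sigma,n}(x)$ its coefficients in the orthonormal basis $(2\pi T)^{-1/2}e^{\iu(\sigma t+ny)}$, where $\sigma\in\frac{2\pi}T\Z$ and $n\in\Z$. The next lemma shows that $O(TA^3)$ numbers determine a trajectory near $x=x_0$ up to $e^{-cA}$.

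\begin{lemma}\label{lem-measure}
There are $c_0\in(0,a/8)$ and $C_0>0$, depending only on $q$ and $a$, such that the following holds for $A$ large in terms of $M$ and $T$. Let $g$ be a difference of two trajectories such that, for $x\in J$,
\[
|g|\le M,\qquad|(\partial_t-\partial_x^2-q^2\partial_y^2)g|\le M|g|,\qquad g(0)=g(T)=0 .
\]
Assume that $|g_{\sigma,n}(x_0)|+|g_{\sigma,n}'(x_0)|\le e^{-A}$ whenever $|\sigma|+n^2\le C_0A^2$. Then $g$ and $\partial_xg$ have $L^2$ norm at most $e^{-c_0A}$ on $(0,T)\times\{|x-x_0|\le c_0\}\times\T$.
\end{lemma}

\begin{proof}
Let $U=n^2q^2$, and fix $\kappa\ge1$ with $2|q'|\le\kappa|q|$ on $J$, so that $|U'|\le\kappa U$. Set
\[
\rho=Ae^{-\kappa|x-x_0|},\qquad\phi=(\rho-A)/\kappa\le0 .
\]
We claim that, for $z\in H^2_0(J)$ and large $A$,
\begin{equation}\label{eq-carleman}
A^2\|e^\phi z\|^2+\|e^\phi z'\|^2\le C\big\|e^\phi\big(z''-(U+\iu\sigma)z\big)\big\|^2,
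\end{equation}
provided that either $|\sigma|+n^2>C_0A^2$ or $z(x_0)=z'(x_0)=0$.

\step1{High frequencies} Multiply $z''-(U+\iu\sigma)z$ by $-e^{2\phi}\bar z$ and integrate. Since $|\phi'|\le A$, the modulus of the result is at least
\[
\int_Je^{2\phi}\Big(2^{-1/2}\big(|z'|^2+(U+|\sigma|)|z|^2\big)-2A|z||z'|\Big).
\]
As $|q|$ is bounded below on $J$, this gives \eqref{eq-carleman} if $|\sigma|+n^2>C_0A^2$ with $C_0$ large.

\step2{Vanishing Cauchy data} We treat the right half of $J$; the left half is handled by reflection. With $Z=e^\phi z$, we have $e^\phi(z''-(U+\iu\sigma)z)=Q_1Z+Q_2Z$, where
\[
Q_1=\partial_x^2+\rho^2-U,\qquad Q_2=2\rho\partial_x+\rho'-\iu\sigma .
\]
There are no boundary terms, and integration by parts gives
\begin{align*}
2\Re\langle Q_1Z,Q_2Z\rangle&=\int4\kappa\rho|Z'|^2+(4\kappa\rho^3-\kappa^3\rho+2\rho U')|Z|^2,\\
\Re\langle Q_1Z,\rho Z\rangle&=\int-\rho|Z'|^2+(\rho^3+\tfrac12\kappa^2\rho-\rho U)|Z|^2 .
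\end{align*}
We use $\|Q_1Z\|^2\ge-2\kappa\Re\langle Q_1Z,\rho Z\rangle-\kappa^2\|\rho Z\|^2$ and $U'+\kappa U\ge0$ to obtain
\[
\|Q_1Z+Q_2Z\|^2\ge\int6\kappa\rho|Z'|^2+(2\kappa\rho^3-\kappa^2\rho^2-2\kappa^3\rho)|Z|^2 .
\]
This implies \eqref{eq-carleman} for large $A$.

\step3{Conclusion} Let $\chi\in C_c^\infty(\mathring J)$ be equal to $1$ for $|x-x_0|\le a/8$. On $\supp\chi'$ we have $\phi\le-c_1A$, where $c_1=(1-e^{-\kappa a/8})/\kappa\le\min(1,a/8)$. Since $g(0)=g(T)=0$, the coefficients of $\partial_tg$ are $\iu\sigma g_{\sigma,n}$.

For the high frequencies, we apply \eqref{eq-carleman} to $\chi g_{\sigma,n}$. For the others, we first subtract from $g_{\sigma,n}$ its affine Taylor polynomial at $x_0$. We sum by Parseval's identity, and bound $\partial_xg$ on $\supp\chi'$ by Caccioppoli's inequality. This gives
\[
A^2\|e^\phi\chi g\|^2+\|e^\phi\partial_x(\chi g)\|^2\le CM^2\|e^\phi\chi g\|^2+C_{M,T}\big(e^{-2c_1A}+A^Ce^{-2A}\big).
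\]
The first term on the right is absorbed. Since $\phi\ge-A|x-x_0|$, the lemma follows with $c_0=c_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-neg}]
Let $\mathcal N_R$ be the set of data in $\mathcal X$ that are steered to $0$ in time $T$ by a trajectory bounded by $R$. It suffices to show that each $\mathcal N_R$ is nowhere dense. Suppose that $\mathcal N_R$ is dense in an open neighbourhood of some $f_*\in\mathcal X$.

\step1{Many initial data} Fix a nonzero real $\chi_0\in C_c^\infty(-1,1)$. Let $E_\La$ be the space of functions $\chi_0(\sqrt\La x)Q(y)$, where $Q$ is a real trigonometric polynomial of degree at most $\La^{(1+\gamma)/2}$. By \eqref{eq-q}, $\|\Lc^{1/2}h\|^2\le C_1\La\|h\|^2$ on $E_\La$. Define $A$ by
\[
6C_1\La T=c_0A/4 .
\]
By comparison of volumes, the $L^2$ ball of radius $e^{-c_0A/4}$ in $E_\La$ contains at least
\begin{equation}\label{eq-count-data}
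\exp\big(\tfrac14c_0A\La^{(1+\gamma)/2}\big)
\end{equation}
points $h_i$ at mutual distances at least $e^{-c_0A/2}$. On $E_\La$, each $C^k$ norm is bounded by a power of $\La$ times the $L^2$ norm. So for large $\La$, all the $f_*+h_i$ lie in the closure of $\mathcal N_R$. Approximating them closely enough, we get trajectories $f_i$ bounded by $R$, with $f_i(T)=0$, such that every difference $g=f_i-f_j$ with $i\ne j$ satisfies
\begin{equation}\label{eq-separated}
\|g(0)\|\ge\tfrac12e^{-c_0A/2},\qquad\|\Lc^{1/2}g(0)\|^2\le2C_1\La\|g(0)\|^2 .
\end{equation}

\step2{Few measurements} These differences satisfy the three displayed conditions of Lemma \ref{lem-measure}, with $M$ depending on $F$ and $R$. To each $i$ we attach the numbers $g_{\sigma,n}(\pm a/2)$ and $g'_{\sigma,n}(\pm a/2)$, where $g=f_i-f_1$ and $|\sigma|+n^2\le C_0A^2$. There are at most $CTA^3$ of them. The ordinary differential equation satisfied by $g_{\sigma,n}$ bounds each of them by $C_{M,T}A^2$. For large $A$, the possible lists thus fall into at most
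\begin{equation}\label{eq-count-cells}
\exp(CTA^4)
\end{equation}
cubes of side $e^{-A}/4$, where $C$ depends only on $q$ and $a$. The number \eqref{eq-count-data} exceeds \eqref{eq-count-cells} as soon as
\[
\La^{(1+\gamma)/2}>C_2T^4\La^3,
\]
where $C_2$ also depends only on $q$ and $a$. This holds for large $\La$ if $\gamma>5$, or if $\gamma=5$ and $T<T_0:=C_2^{-1/4}$. In these cases two indices $i\ne j$ have their lists in the same cube.

\step3{Conclusion} Lemma \ref{lem-measure} applies to $g=f_i-f_j$ at both points $\pm a/2$. Let $\chi(x)$ be a cutoff equal to $1$ for $|x|\le a/2$ and to $0$ for $|x|\ge a/2+c_0$. Then
\[
(\partial_t+\Lc)(\chi g)=\chi\big(F(f_i)-F(f_j)\big)-2\chi'\partial_xg-\chi''g,
\]
with $\chi g(0)=g(0)$ and $\chi g(T)=0$. Lemma \ref{lem-backward} gives $\|g(0)\|\le Ce^{c_0A/4}e^{-c_0A}$. For large $\La$, this contradicts \eqref{eq-separated}.
\end{proof}

\subsection{Analytic nonlinearities}

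\begin{proof}[Proof of Theorem \ref{th-analytic}]
We write $h_k(t,x)$ for the Fourier coefficients in $y$ of a function $h$.

\step1{Analyticity in $y$} Let $J\subset(-a,a)$ be a compact interval with nonzero endpoints, and let $J'$ be a compact interval in its interior. Choose $\varrho\in C^2(J)$, nonnegative, zero on $\partial J$ and at least some $\rho>0$ on $J'$, with $\varrho'^2+|\varrho''|\le q^2$. This is possible by taking $\varrho$ small, and constant near $0$ if $0\in J$. The norm
\[
\|h\|_\varrho=\sum_{k\in\Z}\ \sup_{(0,T)\times J}e^{|k|\varrho(x)}|h_k(t,x)|
\]
is submultiplicative. Since $(-\partial_x^2+k^2q^2)e^{-|k|\varrho}\ge0$, the maximum principle applies to each Fourier coefficient. It shows that the solution $z$ of the linear equation on $(0,T)\times J\times\T$, with source $h$ and zero initial datum, satisfies
\[
\|z\|_\varrho\le\sum_k\sup_{(0,T)\times\partial J}|z_k|+T\|h\|_\varrho .
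\]
Let $f$ be a trajectory with $|f|\le2\eta$, whose initial datum vanishes in a fixed neighbourhood of $J\times\T$. The equation is uniformly parabolic near $\partial J$, so interior estimates give $|\partial_y^2f|\le C\eta$ there. The sum over $\partial J$ above is therefore $O(\eta)$ for $f$. If $\eta$ is small, the contraction principle gives a solution of the semilinear equation on $J\times\T$ with the same initial and boundary values as $f$, and with norm $O(\eta)$. By uniqueness it equals $f$. In particular, for small $\eta$,
\begin{equation}\label{eq-wiener}
\sum_ke^{\rho|k|}\sup_{(0,T)\times J'}\big(|f_k|+|F'(f)_k|\big)\le1 .
\end{equation}
The number $\rho$ does not depend on $T$.

\step2{Two trajectories with the same control} Consider the three pairs $(J,J')$ given by
\[
\big([-\tfrac{3a}4,\tfrac{3a}4],[-\tfrac{2a}3,\tfrac{2a}3]\big)\qquad\text{and}\qquad\pm\big([\tfrac a8,\tfrac{3a}4],[\tfrac a6,\tfrac{2a}3]\big),
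\]
and fix $\rho$ and $\eta$ that are suitable for all of them. Assume local null-controllability in time $T$. With $\chi_0$ as in the previous proof and $n$ large, the datum
\[
f_0=\delta\chi_0\big(n^{1/(1+\gamma)}x\big)\cos ny,\qquad\delta=e^{-\rho n/2},
\]
is steered to $0$ by a trajectory $f$ with $|f|\le\eta$. Let $\tilde f$ be the solution with the same control and zero initial datum. By Gronwall's lemma in $L^\infty$, it exists on $[0,T]$, and $g=f-\tilde f$ satisfies $|g|\le C\delta$. Hence
\[
(\partial_t+\Lc)g=F'(\tilde f)g+O(\delta^2),\qquad g(0)=f_0,\qquad g(T)=-\tilde f(T).
\]
Estimate \eqref{eq-wiener} holds for $\tilde f$ on $\{|x|\le2a/3\}$, and for $f$ on $\{a/6\le|x|\le2a/3\}$.

\step3{Conclusion} Let $\Pi$ be the Fourier multiplier in $y$ with symbol $\Pi(k)=\min(1,e^{\rho(|k|-n)})$. Then
\[
\Pi(k)\le e^{\rho|k-k'|}\Pi(k'),\qquad\Pi(k)\le\delta^2e^{\rho|k|}.
\]
The first inequality and \eqref{eq-wiener} give $\|\Pi(F'(\tilde f)g)\|_{L^2(\T)}\le\|\Pi g\|_{L^2(\T)}$ for $|x|\le2a/3$. The second one shows that $\Pi g=O(\delta^2)$ for $a/6\le|x|\le2a/3$, and that $\Pi g(T)=O(\delta^2)$ for $|x|\le2a/3$. By Caccioppoli's inequality, $\partial_x\Pi g$ is $O(\delta^2)$ in $L^2$ on $\{a/4\le|x|\le a/2\}$.

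Let $\chi(x)$ be equal to $1$ for $|x|\le a/4$ and to $0$ for $|x|\ge a/2$. We apply Lemma \ref{lem-backward} to $\chi\Pi g$, whose initial value is $f_0$, with $\La=C_1n^{2/(1+\gamma)}$. Here $C_1$ does not depend on $T$. We get
\[
\delta n^{-1/2}\le C\exp\big(3C_1Tn^{2/(1+\gamma)}\big)\delta^2 .
\]
This is false for large $n$ if $\gamma>1$, or if $\gamma=1$ and $T<T_1:=\rho/(6C_1)$.
\end{proof}

\section{Spectral analysis}\label{sec-spec}

We return to the notation of Section \ref{sec-pos} and prove the three statements that were postponed.

\subsection{Eigenvalues and eigenfunctions}

Let $U=n^2q^2$ and $0<\lambda\le\La$. Let $\f\neq0$ be a real solution of $-\f''+U\f=\lambda\f$ on $[0,L_+]$ with $\f(L_+)=0$. The function $E=\f'^2+(\lambda-U)\f^2$ is nonincreasing, since $E'=-U'\f^2$. On $\{U\le\lambda\}$, we thus have $\f'^2\le E(0)$. On the interval $\{U\ge\lambda\}$, $|\f|$ is convex and strictly decreasing, so $|\f'|$ is positive and nonincreasing. On that interval we also use $E\ge E(L_+)\ge0$. We obtain
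\begin{equation}\label{eq-sonin}
\f'^2\le\f'(0)^2+\lambda\f(0)^2\ \text{ on }[0,L_+],\qquad(\log|\f|)'\le-\sqrt{U-\lambda}\ \text{ on }\{U\ge\lambda\}.
\end{equation}
The symmetric statements hold on $[-L_-,0]$.

Let now $\f=\f_\alpha$ for a mode $\alpha$. Its critical points lie in $\{U<\lambda_\alpha\}$. On this interval, the derivative of $\f^2+\f'^2/(\lambda_\alpha-U)$ has the sign of $U'$, so this function is smallest at $0$. Together with \eqref{eq-sonin} and $\|\f\|_{L^2}=1$, this gives
\begin{equation}\label{eq-lower}
\f'(0)^2+\lambda_\alpha\f(0)^2\ge c,\qquad|\f(x_1)|\ge c\La^{-1/2}\ \text{ whenever }\f'(x_1)=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-spec}]
The lower bound on $\lambda_{n,j}$ follows by comparison with $-\partial_x^2$ on $I$, and with $-\partial_x^2+cn^2|x|^{2\gamma}$ on $\R$ after scaling. The $L^\infty$ bound follows from $\|\f_\alpha'\|_{L^2}^2\le\lambda_\alpha$.

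The $j-1$ interior zeros of $\f_{n,j}$ lie in $\{U<\La\}$, an interval of length at most $C(\La/n^2)^{1/(2\gamma)}$. By Sturm's theorem they are at least $\pi/\sqrt\La$ apart. So $j\le C(N/|n|)^{1/\gamma}$, which implies (i).

For (ii), let $\f_\pm$ be the solutions vanishing at $\pm L_\pm$, and write $(\f_\pm,\f_\pm')(0)=r_\pm(\sin\vartheta_\pm,\cos\vartheta_\pm)$. The Wronskian identity and \eqref{eq-sonin} give
\[
0<\frac{d}{d\lambda}(\vartheta_--\vartheta_+)=\frac1{r_-^2}\int_{-L_-}^0\f_-^2+\frac1{r_+^2}\int_0^{L_+}\f_+^2\le C\La .
\]
The eigenvalues are the points where $\vartheta_--\vartheta_+\in\pi\Z$, and (ii) follows.

For (iii), let $b=|n|+\sqrt\La$. The equation gives $\|\f_\alpha\|_{H^2(I_0)}\le Cb^2\|\f_\alpha\|_{L^2(I_0)}$. By Gronwall's lemma, $b|\f_\alpha|+|\f_\alpha'|$ varies on $I$ by a factor at most $e^{Cb}$.
\end{proof}

\subsection{Switching off a travelling wave}

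Fix $x\in I$. By \eqref{eq-gronwall}, $\mu\mapsto\psi_\mu(x)$ is entire of order at most $1/2$. Consider $-\partial_x^2+m^2q^2$ on $(-L_-,x)$ with Dirichlet conditions in Case I. In Case II, consider it between $0$ and $x$, with a Neumann condition at $0$ and a Dirichlet condition at $x$. Let $\beta_j(x)$ be its eigenvalues. The zeros of $\mu\mapsto\psi_\mu(x)$ are the points $-\beta_j(x)$, and they are simple. By Hadamard's theorem,
\begin{equation}\label{eq-product}
\psi_\mu(x)=\psi_0(x)\prod_{j\ge1}\Big(1+\frac\mu{\beta_j(x)}\Big),\qquad\psi_0(x)>0,\qquad\beta_j(x)\ge cj^2 .
\end{equation}
The product is empty for $x=0$ in Case II.

\begin{proof}[Proof of Lemma \ref{lem-carrier}]
We move the complex frequency $\La+\iu\sigma$ slowly into the left half-plane, staying far from the zeros of \eqref{eq-product}.

\step1{Definition of $V$} Set
\[
b(t)=\exp(-\La e^{-t/\ell}),\qquad\varrho=\La(1-2b),\qquad\varsigma=\sigma+2\La b,\qquad\mu=\varrho+\iu\varsigma,
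\]
and
\[
r(t)=\exp\Big((\La+\iu\sigma)t+(2\iu-2)\La\int_{-\infty}^tb\Big),
\]
so that $r'=\mu r$. We consider these functions in the strip $|\Im t|\le3\ell^2$. For real $t$ and $|s|\le3\ell^2$, we have $b(t+\iu s)=\exp(e^{-\iu s/\ell}\log b(t))$. Distinguishing the cases $b(t)\ge\La^{-2}$ and $b(t)<\La^{-2}$, we find $b(t+\iu s)=(1+o(1))b(t)+O(1/\La)$. Hence, uniformly in the strip,
\begin{equation}\label{eq-mu}
\varsigma(t+\iu s)=(1+o(1))\varsigma(t),\qquad\Re\mu+\Im\mu\ge\La/2,\qquad|\mu|\le C\La,\qquad|\mu'|\le C\La/\ell .
\end{equation}
Since $\int_0^\infty(1-b)\le\ell(1+\log\La)$, we have $|r(t)|\le Ke^{-\La|\Re t|}$. For $\Re t\le3\ell$, we also have $|r(t)-e^{(\La+\iu\sigma)t}|\le e^{-c\La}$.

Write $\psi_\mu(x)=\sum_ia_i(x)\mu^i$. By \eqref{eq-gronwall} and Cauchy's inequalities, $|a_i|+|a_i'|\le e^{CA}C^i/i!^2$. Define
\[
\Psi(t,x)=\sum_{i\ge0}a_i(x)r^{(i)}(t),\qquad V=\Re\big(e^{\iu my}\Psi\big).
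\]
We have $a_i''-m^2q^2a_i=a_{i-1}$, with $a_{-1}=0$, so $V$ is a free solution. Cauchy's inequalities give
\[
|\Psi(t,x)|+|\partial_x\Psi(t,x)|\le e^{CA}\sup_{|z|\le\ell^2}|r(t+z)|\qquad(|\Im t|\le\ell^2).
\]
This proves (i). The same bound, applied to $r(t)-e^{(\La+\iu\sigma)t}$ in place of $r$, proves (ii).

\step2{Approximation of $\Psi$} We claim that, for $|\Im t|\le\ell^2$ and $x\in I$,
\begin{equation}\label{eq-wkb}
\Psi(t,x)=r(t)\,\psi_{\mu(t)}(x)\,e^{O(1/\ell)} .
\end{equation}
In particular, $\Psi$ does not vanish. Fix $t$ and $x$, and set $\mu_0=\mu(t)$ and $b_j=1/(\beta_j+\mu_0)$. By \eqref{eq-mu}, $|b_j|\le C/(j^2+\La)$. So $\sum|b_j|\le C\La^{-1/2}$ and $\sum|b_j|^2\le C\La^{-3/2}$. With $z_0=\sum b_j$, formula \eqref{eq-product} reads
\[
\psi_{\mu_0+\xi}=\psi_{\mu_0}e^{z_0\xi}G(\xi),\qquad G(\xi)=\prod_j(1+b_j\xi)e^{-b_j\xi}=\sum_iG_i\xi^i .
\]
We have $|(1+w)e^{-w}|\le\exp\min(|w|^2/2,2|w|)$. Hence $G_0=1$ and, for $i\ge1$,
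\begin{equation}\label{eq-Gi}
|G_i|\le\min\Big(\big(C\La^{-3/4}/\sqrt i\big)^i,\ \big(C\La^{-1/2}\big)^i/i!\Big).
\end{equation}

Let $\tilde r(z)=e^{-\mu_0z}r(t+z)$. Conjugation by $e^{\mu_0z}$ replaces $\partial_z$ by $\mu_0+\partial_z$, and $e^{z_0\partial_z}$ is the translation by $z_0$. All the series involved converge absolutely, because $\La^{-1/2}\ll\ell^2$. Therefore
\[
\Psi(t,x)=\psi_{\mu_0}(x)\,\tilde r(z_0)\sum_iG_iY^{(i)}(0),\qquad Y(z)=\frac{\tilde r(z_0+z)}{\tilde r(z_0)} .
\]
The logarithmic derivative of $\tilde r$ is $\mu(t+z)-\mu_0=O(\La|z|/\ell)$. So $\tilde r(z_0)=r(t)e^{O(1/\ell)}$ and, with $R_0=\ell\La^{-1/2}$,
\[
|Y(z)|\le\exp\big(C(1+|z|^2/R_0^2)\big)\qquad(|z|\le\ell^2).
\]
Cauchy's inequality on the circle of radius $\min(R_0\sqrt i,\ell^2)$, combined with \eqref{eq-Gi}, gives
\[
|G_iY^{(i)}(0)|\le\big(C\La^{-1/4}\ell^{-1}\big)^i+\big(C\La^{-1/2}\ell^{-2}\big)^i\qquad(i\ge1).
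\]
Thus $\sum_iG_iY^{(i)}(0)=1+o(1)$, and \eqref{eq-wkb} follows.

\step3{The harmonics of $F(V)$} Let $t$ be real and $t_\pm=t\pm\iu\ell^2$. The functions $\varrho$ and $\varsigma$ are real on $\R$, so
\[
\log\Big|\frac{r(t_+)}{r(t_-)}\Big|=-\int_{-\ell^2}^{\ell^2}\varsigma(t+\iu s)\,ds=-(2+o(1))\ell^2\varsigma(t).
\]
For the same reason, $\mu(t_+)-\overline{\mu(t_-)}=2\iu\varsigma(t_+)$. Since $|\beta_j+\mu(t_\pm)|\ge c(j^2+\La)$, formula \eqref{eq-product} gives $\log|\psi_{\mu(t_+)}/\psi_{\mu(t_-)}|=O(\La^{-1/2}\varsigma(t))$. We have $\varsigma(t)\ge\sigma\ge\ell^{-4}$, so \eqref{eq-wkb} yields
\begin{equation}\label{eq-ratio}
|\Psi(t_+,x)|\le e^{-\ell^2\sigma}|\Psi(t_-,x)| .
\end{equation}

The moment in (iii) vanishes unless $n=km$ with $k\in\Z$, and by conjugation we may assume $k\ge0$. By homogeneity, the coefficient of $e^{\iu kmy}$ in $F(V)$ is a bounded constant times
\[
\exp\Big(\frac{p+k}2\log\Psi(t,x)+\frac{p-k}2\,\overline{\log\Psi(\bar t,x)}\Big).
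\]
This is holomorphic for $|\Im t|\le\ell^2$. By \eqref{eq-wkb}, the ratio $|\Psi(t,x)/\Psi(\bar t,x)|$ is bounded in this strip, so the expression is $O(e^{-p\La|\Re t|})$ at infinity. Since $\lambda_\alpha<p\La$, we may move the integral that defines the moment to the line $\Im t=\ell^2$. On this line, \eqref{eq-ratio} bounds the expression by $Ke^{-k\ell^2\sigma/2}e^{-p\La|\Re t|}$. This proves (iii).
\end{proof}

\subsection{Lower bound for the coupling integrals}

For imaginary $\zeta$, the integrand of \eqref{eq-J} oscillates rapidly. We avoid estimating it there. Instead we bound $J_\alpha$ from above in a half-disc and from below at one real point.

\begin{proof}[Proof of Lemma \ref{lem-coupling}]
Write $\f=\f_\alpha$, $\psi_\pm=\psi_{\La\pm\zeta}$, $\Theta=\psi_-/\psi_+$ and $\tilde\psi=\tilde\psi_{k\zeta-\lambda_\alpha-(p-1)\La}$. Then
\[
J_\alpha=\int_I\theta^p\f\,\Wc\,dx,\qquad\Wc=\Theta^{k/2}(\psi_-\psi_+)^{(p-1)/2}\,\tilde\psi .
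\]

\step1{Reduction to a real value of $\zeta$} Let $\mathcal H=\{\Re\zeta>0,\ |\zeta|<4\sigma_0\}$. By \eqref{eq-product},
\begin{equation}\label{eq-blaschke}
\Theta=\prod_j\frac{\beta_j+\La-\zeta}{\beta_j+\La+\zeta},
\end{equation}
so $|\Theta|\le1$ on $\overline{\mathcal H}$. With \eqref{eq-k} and \eqref{eq-gronwall}, we see that $J_\alpha$ is holomorphic in $\mathcal H$, continuous on $\overline{\mathcal H}$, and bounded by $e^{CA}$. Steps 2 and 3 will show that
\begin{equation}\label{eq-real-point}
|J_\alpha(\sigma_0)|\ge e^{-CA}.
\end{equation}
The function $CA-\log|J_\alpha|$ is nonnegative and superharmonic. On the segment $-\iu[\sigma_0,2\sigma_0]$, the harmonic measure of $\mathcal H$ seen from $\sigma_0$ has density at least $c/\sigma_0$, by scaling. So \eqref{eq-real-point} implies that the mean of $CA-\log|J_\alpha|$ over this segment is $O(A)$. The lemma then follows from Markov's inequality.

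From now on $\zeta=\sigma_0$ and $s=k\sigma_0\in[\ell S/2,S]$. The functions $\psi_\pm$ are positive on $I$. Let $x_0=-L_-$ in Case I and $x_0=0$ in Case II. The Wronskian identity gives
\begin{equation}\label{eq-wronskian}
\big(\log\Theta^{k/2}\big)'(x)=-\frac s{(\psi_-\psi_+)(x)}\int_{x_0}^x\psi_-\psi_+ .
\end{equation}

\step2{Case II} Here $s\ge\La^2\ell^3/2$. We have $m\le\La$, and $m\le N/\sqrt\La=C\La^{\gamma/2}$ by \eqref{eq-k}. Using the first bound if $\gamma\ge2$ and the second if $\gamma\le2$, we get $m^2q^2\le C\La$ for $|x|\le\La^{-1/4}$. On this interval, $|\psi_\pm'|\le C\sqrt\La\,\psi_\pm$. In the variable $\xi=\sqrt s\,x$, formula \eqref{eq-wronskian} then shows that
\begin{equation}\label{eq-gauss}
\Theta^{k/2}\le\exp\big(-c\min(\xi^2,|\xi|\sqrt{s/\La})\big)\qquad(|x|\le\La^{-1/4}),
\end{equation}
and that $\Theta^{k/2}\to e^{-\xi^2/2}$ locally uniformly as $\La\to\infty$. By \eqref{eq-wronskian}, $\Theta$ decreases with $|x|$. So $\Theta^{k/2}\le\exp(-cs\La^{-3/4})\le e^{-\La}$ for $|x|\ge\La^{-1/4}$, and this region contributes $O(e^{-\La/2})$ to $J_\alpha$.

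Write $(\f(0),\f'(0)/\sqrt s)=\rho(\cos\vartheta,\sin\vartheta)$. By \eqref{eq-lower}, $\rho^2\ge c/s$. By \eqref{eq-sonin} and Gronwall's lemma, for $|x|\le\La^{-1/4}$,
\[
|\f|\le\rho(1+|\xi|),\qquad(\psi_-\psi_+)^{(p-1)/2}|\tilde\psi|\le C\rho e^{C|\xi|}.
\]
For bounded $\xi$, we have $n^2q^2\le C\La=o(s)$. The rescaled differential equations therefore give, locally uniformly in $\xi$,
\[
\f=\rho\big(\cos\vartheta+\xi\sin\vartheta+o(1)\big),\qquad
\tilde\psi=\rho\big(\cos\vartheta\cosh\xi+\sin\vartheta\sinh\xi+o(1)\big),\qquad\psi_\pm=1+o(1).
\]
All these estimates are uniform in $\alpha$ and $D$. By \eqref{eq-gauss} and dominated convergence,
\[
\frac{\sqrt s}{\rho^2}J_\alpha(\sigma_0)=\int_\R\big(\cos^2\vartheta\cosh\xi+\sin^2\vartheta\;\xi\sinh\xi\big)e^{-\xi^2/2}\,d\xi+o(1)=\sqrt{2\pi e}+o(1).
\]
This proves \eqref{eq-real-point} in Case II.

\step3{Case I} Here $\La^{3/2}\ell^2/2\le s\le A\sqrt\La$. In particular $\tilde\psi>0$ and $\Wc>0$. We show that the first arch of $\f$ dominates the integral.

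Let $x_1$ be the leftmost critical point of $\f$, and $h=\La^{-1/2}$. We may assume that $\f>0$ on $(-L_-,x_1]$. Since $\f''\ge-\La\f$ as long as $\f\ge0$, estimate \eqref{eq-lower} gives $\f\ge c\La^{-1/2}$ on $[x_1,x_1+h]$. We have $n|q(x_1)|\le\sqrt\La$ and $n\ge A$. So $x_1\to0$, and $\theta=1$ on $[-L_-,x_1+h]$. By \eqref{eq-q} and $n\le N$, we also have $n|q|\le C\sqrt\La$ on $[x_1-2h,x_1+2h]$. Hence $m|q|\le C$ there, by \eqref{eq-k}.

Let $Q=\sqrt\La+m\max(q,0)$, which is nondecreasing. If a positive function $\psi$ satisfies $\psi''\le b^2\psi$ on $[x-h,x]$, comparison for the Riccati equation gives $(\psi'/\psi)(x)\le b\coth(bh)\le b+1/h$. Therefore
\[
0<\psi_\pm'/\psi_\pm\le CQ,\qquad0<\tilde\psi'/\tilde\psi\le C(\sqrt s+Q)\qquad(x\ge x_1-h).
\]
Keeping only the interval $[x-1/Q(x),x]$ in \eqref{eq-wronskian}, we get
\[
(\log\Wc)'\le-cs/Q+C(\sqrt s+Q)\qquad(x\ge x_1).
\]
Let $x_2\ge x_1+h$ be the largest point of $\overline I$ where $mq\le\sqrt\La$. On $[x_1,x_2]$, we obtain $(\log\Wc)'\le-c\La\ell^2$. On $(x_2,L_+)$, estimates \eqref{eq-sonin} and \eqref{eq-k} give $(\log|\f|)'\le-nq/2\le-\sqrt\La\,Q/4$, whereas $(\log\Wc)'\le C\La^{1/4}Q$. So $|\f|\Wc$ decreases there.

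Set $\Wc_1=\Wc(x_1+h/2)$. The integrand is positive on $(-L_-,x_1+h]$, and the interval $[x_1,x_1+h/2]$ contributes at least $c\Wc_1/\La$. On $[x_1+h,L_+)$, we have shown that
\[
|\f|\Wc\le C\sqrt\La\,\exp(-c\sqrt\La\,\ell^2)\,\Wc_1 .
\]
Thus $J_\alpha(\sigma_0)\ge c\Wc_1/\La$. Finally, $\psi_\pm$ and $\tilde\psi$ are at least $x+L_-$ by convexity, and \eqref{eq-blaschke} gives $\Theta^{k/2}\ge\exp(-Cs/\sqrt\La)\ge e^{-CA}$. So $\Wc_1\ge e^{-CA}$, which proves \eqref{eq-real-point} in Case I.
\end{proof}

\section{Critical degeneracy exponent}

\begin{proof}[Proof of Theorem \ref{th-main}]
If $\gamma<\gamma_*$, the result is Theorem \ref{th-pos}(ii), including its last sentence when $F$ is a polynomial.

Let $\gamma\ge\gamma_*$, and choose a small $a>0$ with $\omega\subset\{|x|>a\}$. If $F$ is a polynomial, then $F(0)=F'(0)=0$ and Theorem \ref{th-analytic} applies. Otherwise $\gamma\ge5$. Local null-controllability in time $T$ would allow us to steer a whole neighbourhood of $0$ in $\mathcal X$ to zero. By Baire's theorem such a neighbourhood is not meagre, so Theorem \ref{th-neg} forces $T\ge T_0$.
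\end{proof}

\end{document}
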